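\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\lgr}{\mathfrak l}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\tn}{O(R^{-\infty})}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Condensation of a lattice gas of hydrogen atoms\\ by van der Waals forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
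\maketitle

\begin{abstract}
We derive a first-order phase transition from the van der Waals--London attraction, starting from the many-electron Schr\"odinger equation. Protons may occupy the sites of a cubic lattice of large spacing $R$. The energy of a configuration is the exact ground state energy of the electrons, which move in $\R^3$ with the full Coulomb interaction. We prove that at all temperatures below a small constant times $R^{-6}$ the density jumps from nearly zero to nearly one at a single value of the chemical potential. The main step is a remainder estimate for the van der Waals--London law in which the error is proportional to an area. It holds for any number of atoms and for cuts of any shape. The electrons may be spinless or have spin $1/2$.
\end{abstract}

\section{Introduction}

A vapour of neutral atoms condenses when it is cooled. The accepted explanation has two halves. London \cite{Lo} deduced from quantum mechanics that distant atoms attract each other, and van der Waals had argued that such an attraction produces a liquid. Both halves have rigorous versions. However, the first concerns a fixed number of atoms, while a phase transition is a property of an infinite system. In this paper we join the two halves for hydrogen atoms on a dilute lattice.

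We first formulate the problem. Let $\LL=R\Z^3$ and let $Y\subset\LL$ be a finite set of protons. The Born--Oppenheimer Hamiltonian of $N$ electrons is
\[
H^N(Y)=\sum_{a=1}^N\Big(-\Delta_{x_a}-\sum_{y\in Y}\frac1{|x_a-y|}\Big)
+\sum_{a<a'}\frac1{|x_a-x_{a'}|}+\sum_{\{y,y'\}\subset Y}\frac1{|y-y'|}.
\]
It acts on $\bigwedge^NL^2(\R^3;\mathbb C^q)$, with $q=1$ or $q=2$. Let $E_N(Y)$ be the bottom of its spectrum. One atom has energy $-\frac14$, so the interaction energy is
\[
W(Y)=E_{|Y|}(Y)+\tfrac14|Y| .
\]
Let $h=-\Delta-|x|^{-1}+\frac14$, with normalized ground state $\phi$. London's constant is
\[
\sigma=\lan f\,\phi\otimes\phi,(h\otimes1+1\otimes h)^{-1}f\,\phi\otimes\phi\ran>0,
\qquad f=x_1\cdot x_2-3(x_1\cdot v)(x_2\cdot v),
\]
where $v$ is any unit vector. The van der Waals--London law says that $W(Y)$ is close to $-\sum\sigma|y-y'|^{-6}$, the sum being over pairs.

An expansion for two atoms was obtained by Morgan and Simon \cite{MS}, and a general upper bound by Lieb and Thirring \cite{LT}. Anapolitanos and Sigal \cite{AS} proved the law for a fixed number $M$ of atoms. Anapolitanos \cite{A} estimated the remainder in terms of $M$, under the condition $R\geq CM^{4/3}$. Later work treats other kinetic energies \cite{BHHV} and derivatives \cite{ALR}, again for fixed $M$. Thermodynamic limits of Coulomb systems are known to exist \cite{Fe,HLS,LS}, but these results do not locate phase transitions.

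On the other side, condensation of lattice gases with a given attraction goes back to Lee and Yang \cite{LY}. The theory of Pirogov and Sinai \cite{PS} removes the need for a symmetry between the phases, and it has quantum versions for short-range interactions \cite{BKU,DFF}. Kennedy and Lieb \cite{KL} proved ordering of nuclei caused by free lattice electrons. Transitions for specially chosen classical interactions in the continuum are proved in \cite{LMP,HJLP,DR,O}. We know of no earlier derivation of a phase transition from London forces in the Coulomb Hamiltonian.

Let $\Lambda_L=\{R,2R,\dots,LR\}^3$. At temperature $T$ and chemical potential $\nu$ the pressure is
\begin{equation}\label{pressure}
p(T,\nu)=\lim_{L\to\infty}\frac T{L^3}\log\sum_{Y\subset\Lambda_L}e^{-(W(Y)-\nu|Y|)/T}.
\end{equation}
It is convex in $\nu$, and its derivative is the fraction of occupied sites. Our main result is the following.

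\begin{theorem}\label{main}
For every $\eta>0$ there are $\theta_0,R_0>0$ with the following property. If $R\geq R_0$ and $0<T\leq\theta_0\sigma R^{-6}$, then the limit \eqref{pressure} exists, and there is a $\nu_c$ at which the left and right derivatives satisfy
\[
\partial_\nu^-p(T,\nu_c)\leq\eta,\qquad \partial_\nu^+p(T,\nu_c)\geq1-\eta .
\]
Moreover,
\[
\nu_c=-\frac{\sigma}{2R^6}\Big(\sum_{z\in\Z^3\setminus\{0\}}|z|^{-6}+O(R^{-1/4})\Big).
\]
\end{theorem}

The proof rests on a remainder estimate, which is most natural when the number of electrons is free. Define $c_1$ by
\begin{equation}\label{c1}
4c_1=\inf\operatorname{spec}\Big(h\otimes1+1\otimes h+\tfrac14\big(|x_1-x_2|^{-1}-1\big)_+\Big)\quad\text{on }L^2(\R^6).
\end{equation}
Since $h$ has a simple, isolated zero eigenvalue, $0<4c_1\leq\frac14$. Put $\mu=-\frac14+c_1<0$ and
\[
W_\mu(Y)=\inf_N\big(E_N(Y)-\mu(N-|Y|)\big)+\tfrac14|Y|,\qquad
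\cR(Y)=W_\mu(Y)+\sum_{\{y,y'\}\subset Y}\frac{\sigma}{|y-y'|^6}.
\]
For $A\subset\LL$ let $\partial A$ be the set of nearest-neighbour bonds with exactly one end in $A$. Divide $\LL$ into \emph{blocks}, which are cubes of $w^3$ sites with $w=\lceil R^8\rceil$, and set
\[
\|\partial A\|=|\partial A|+w^2\,\#\{\text{blocks that meet }\partial A\}.
\]

\begin{theorem}\label{surface}
There are $C,R_0$ such that the following holds for $R\geq R_0$ and all finite $Y\subset\LL$.

(i) For every finite $A\subset\LL$,
\[
|\cR(Y)-\cR(Y\cap A)-\cR(Y\setminus A)|\leq CR^{-13/2}\|\partial A\| .
\]

(ii) There are numbers $r_z(Y)$, $z\in\LL$, such that for every finite $A\subset\LL$,
\[
\Big|\cR(Y\cap A)-\sum_{z\in A}r_z(Y)\Big|\leq CR^{-25/4}\|\partial A\| .
\]

(iii) If $Y\subset\Lambda_L$ and $L\geq w$, then $|\cR(Y)|\leq CR^{-25/4}L^3$ and $0\leq W(Y)-W_\mu(Y)\leq C_RL^2$.
\end{theorem}

\begin{remark}\rm
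Part (i) says that the energy needed to cleave a large body is the sum of the London energies across the cut, up to $o(R^{-6})$ per unit of area. A remainder proportional to the number of atoms, however small, would not give Theorem \ref{main}. It would not distinguish a jump of the density from a steep continuous rise.
\end{remark}

\begin{remark}\rm
We assume neither a spectral gap nor the absence of ions. Neither should be expected in general. Dispersion forces induce small static dipoles, and in a very large sample their potential can become large enough to move electrons between atoms.
\end{remark}

\begin{remark}\rm
The lattice is essential to our proof. Condensation of freely moving atoms remains open. We also do not treat other atoms, thermally excited electrons, or temperatures close to the critical one.
\end{remark}

\textbf{Sketch of the proof of Theorem \ref{surface}.}
We first show that the electrostatic potential in a ground state is bounded, uniformly in $Y$. It therefore costs only $O(\kappa^2)$ per unit volume to replace the Coulomb kernel by a Yukawa kernel of mass $\kappa$ in a collar around the cut. The collar shields its two sides from each other. If $\kappa\gg R^{-9}$, the induced dipoles cannot sustain ions in the collar, and we may confine one electron to each atom there. The remaining coupling across the cut is weak and gives London's formula. The total cost of the collar is small compared with $R^{-6}$ per bond if $\kappa\ll R^{-8}$. We take $\kappa=R^{-35/4}$.

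\textbf{Sketch of the proof of Theorem \ref{main}.}
We have no cluster expansion. Instead, Theorem \ref{surface}(ii) and Shearer's entropy inequality show that a region in one phase has at least its share of the true bulk free energy, up to a small surface term. Suppose the density needed an interval of length $\Delta>0$ to rise from $\eta$ to $1-\eta$. A Peierls estimate for contours of size at least $n$ then gives $\Delta\ls e^{-n}$ for every $n$, which is absurd.

The paper is organized as follows. Section \ref{sec:pre} contains preliminaries. In Section \ref{sec:ref} we reduce Theorem \ref{surface} to three propositions and a lemma, which are proved in Sections \ref{sec:pot}--\ref{sec:ions}. Theorem \ref{main} is proved in Section \ref{sec:cond}.

\medskip
\textbf{Notation.}
\begin{itemize}
\item $R$ is always large. The constants $c,C$, and those implied by $\ls$, are independent of $R$, $Y$ and $A$. The symbols $o(1)$ and $\tn$ refer to $R\to\infty$ and are uniform in $Y$ and $A$.
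\item $\lgr$ denotes a power of $\log R$, which may change from line to line.
\item The \emph{cell} of $z\in\LL$ is the cube of side $R$ centred at $z$.
\item We fix $\kappa=R^{-35/4}$, $d=R^{44/5}$, $D=R^9$, $b=(\log R)^4$ and $\eps=R^{-3}(\log R)^{10}$. Thus $\kappa^{-1}\ll d\ll D$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Screened and weighted Hamiltonians}

We confine the electrons, by Dirichlet conditions, to a cube $\mathfrak B$ that contains the $R$-neighbourhood of $Y$. We work in Fock space. Ground states then exist and can be chosen with a definite particle number. All estimates are uniform in $\mathfrak B$, and the energies converge as $\mathfrak B$ increases to $\R^3$.

Let $n=\sum_pe_p\delta_{x_p}$ be the charge distribution, where $p$ runs over protons ($e_p=1$) and electrons ($e_p=-1$). For a bounded function $m\geq0$ let
\[
G_m=4\pi(-\Delta+m)^{-1},\qquad \Phi_m=G_mn .
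\]
If $m\leq t$, then $G_0-G_m$ is a positive semidefinite kernel bounded by $\sqrt t$. For a weight $\alpha$, and a symmetric kernel $G$ with $G_0-G$ bounded, put
\[
H_\alpha[G]=\sum_a\big(-\nabla_a\cdot\alpha(x_a)\nabla_a-\mu\alpha(x_a)\big)
+\sum_{p<p'}\frac{\alpha(x_p)+\alpha(x_{p'})}2\,\frac{e_pe_{p'}}{|x_p-x_{p'}|}
-\frac12\lan\alpha n,(G_0-G)n\ran .
\]
This is linear in $\alpha$. We write $H=H_1[G_0]$ and $H_m=H_1[G_m]$, with ground state energies $E(Y)$ and $E^m(Y)$. With $e_0=-\frac14-\mu=-c_1$, the quantity $E(Y)-e_0|Y|$ tends to $W_\mu(Y)$ as $\mathfrak B$ increases. Until the limit is taken, $\cR$ is understood to be defined with this quantity.

\subsection{Localization}

Suppose that an outcome $\omega$ is drawn with a probability density $p(\omega|X)$ that depends on the electron positions $X$. The IMS formula reads
\begin{equation}\label{IMS}
\int\lan\sqrt p\,\Psi,H\sqrt p\,\Psi\ran\,d\omega=\lan\Psi,(H+I)\Psi\ran,\qquad
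I=\sum_a\int|\nabla_a\sqrt p|^2d\omega .
\end{equation}
We call $I$ the \emph{information} of the choice. For $H_\alpha[G]$ the term $I$ is replaced by at most $\|\alpha\|_\infty I$. By the Cauchy--Schwarz inequality, forgetting part of $\omega$ does not increase $I$.

We use the following example. Start a Brownian motion with generator $\Delta$ from a probability density $g$. Absorb it at rate $m$, and stop it with mark $j$ at rate $V_j(\xi,X)$. The outcome is the mark $j$ and the stopping point $\xi$, or $\emptyset$ if the motion is never stopped. Then
\begin{equation}\label{BM}
p(j,\xi|X)=u(\xi)V_j(\xi),\qquad u=\Big(-\Delta+m+\sum_jV_j\Big)^{-1}g,\qquad
I\leq\int u\sum_{j,a}|\nabla_a\sqrt{V_j}|^2d\xi .
\end{equation}
Indeed, $4I$ is a Fisher information. It can only increase if the whole path is observed. The score is then a compensated jump martingale, whose variance is the expected time integral of $\sum_{j,a}|\nabla_aV_j|^2/V_j$. Multiplying $(-\Delta+m)\Phi_m=4\pi n$ by $u$ gives
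\begin{equation}\label{green}
\int g\,\Phi_m=\sum_j\int uV_j\,\Phi_m+4\pi\int u\,dn .
\end{equation}

\section{Reformulation of Theorem \ref{surface}}\label{sec:ref}

Let $N(z)=\sum_ae^{-|x_a-z|}$. Our first ingredient is a bound on the potential.

\begin{proposition}\label{pot}
There is $\kappa_0>0$ such that the following holds. Let $m=t1_Z$, where $Z$ is a finite union of cells and $0\leq t\leq\kappa_0^2$. In every ground state of $H_m$, and for all $z\in\R^3$,
\[
\Big\lan N(z)^2+\int_{B_1(z)}\Phi_m^2\Big\ran\ls1 .
\]
\end{proposition}

Now fix a finite set $A\subset\LL$. Let $Z_t$ be the union of the cells within distance $tD$ of the boundary of the union of the cells of $A$. Put $Z=Z_6$ and $m=\kappa^21_Z$. Then
\begin{equation}\label{cost}
\kappa^2|Z|\ls R^{-13/2}\|\partial A\| .
\end{equation}
Let $\Gamma(x)=e^{-\kappa|x|}/|x|$. Let $\Gamma^d$ be $\Gamma$ multiplied by a smooth radial cutoff that goes from $1$ to $0$ between $|x|=d/2$ and $|x|=d$. Let $G^{\rm D}$ be the analogue of $G_m$ with Dirichlet conditions on $Z_1$. Define
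\[
G^\sharp(x,x')=\begin{cases}\Gamma^d(x-x')&\text{if $x\in Z_4$ or $x'\in Z_4$},\\ G^{\rm D}(x,x')&\text{otherwise,}\end{cases}
\qquad H^\sharp_\alpha=H_\alpha[G^\sharp].
\]

Next we choose weights. Let $a$ be the indicator of the cells of $A$, convolved with a fixed smooth probability density scaled to the ball $B_{D/4}$. Let $\pi_z$, $z\in\LL$, be a periodic partition of unity with $|\nabla\sqrt{\pi_z}|\ls1/R$, supported in the cubes of side $4R/3$ about the sites. In particular $\pi_z=1$ on $B_{R/3}(z)$. Put $\bar a=\sum_za(z)\pi_z$. This weight is constant near each site, and $|\nabla\bar a|\ls1/D$. The local energy operator is
\[
H^a=H_{\bar a}[\Gamma]+\tfrac12\lan an,(G_0-\Gamma)n\ran .
\]
It is linear in $a$, and its definition does not involve $Z$.

\begin{lemma}\label{compare}
We have $H_1^\sharp\geq E(Y)-C\kappa^2|Z|$. In a ground state of $H$,
\[
\lan H_1^\sharp\ran\leq E(Y)+\tn|Z|,\qquad |\lan H^a-H^\sharp_{\bar a}\ran|\ls\kappa^2|Z| .
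\]
\end{lemma}

Call a configuration \emph{neutral in the collar} if each ball $B_b(y)$, $y\in Y\cap Z_1$, contains exactly one electron and $Z_1$ contains no other electron. Let $\cE_\alpha(Y)$ be the ground state energy of $H^\sharp_\alpha$ among wave functions supported on such configurations.

\begin{proposition}\label{ions}
Let $\alpha=1+\delta\bar a$ with $|\delta|\leq\frac12$. In a ground state of $H$,
\[
\cE_\alpha(Y)\leq\lan H_\alpha^\sharp\ran+\tn|Z| .
\]
\end{proposition}

For a weight $\alpha$, London's prediction for the weighted energy is
\[
\ell_Y(\alpha)=\sum_{y\in Y}\alpha(y)\Big(e_0-\frac12\sum_{y'\in Y\setminus\{y\}}\frac\sigma{|y-y'|^6}\Big).
\]
Put $\cR^\sharp(Y)=\cE_1(Y)-\ell_Y(1)$. We also use the \emph{confined model}, in which there is one electron in each $B_b(y)$, there are no other electrons, and the kernel is $\Gamma^d$. Its remainder is denoted by $\cR^\infty(Y)$. Electrons outside $Z_1$ have positive energy when there are no protons there. Hence $\cR^\sharp(Y)=\cR^\infty(Y)$ for $Y\subset Z_{1/2}$.

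\begin{proposition}\label{london}
Let $B\subset\LL$ be finite with $\partial B\subset Z_{1/2}$. Let $\alpha$ be $1+\delta$ on the cells of $B$ and $1$ elsewhere, with $|\delta|\leq\frac12$. Then
\[
\cE_\alpha(Y)-\ell_Y(\alpha)=(1+\delta)\cR^\sharp(Y\cap B)+\cR^\sharp(Y\setminus B)+O\big((\delta^2+R^{-1/2})R^{-6}|\partial B|\big).
\]
The same holds in the confined model for every finite $B$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{surface}]
Lemma \ref{compare} and Proposition \ref{ions} with $\delta=0$ give, for every $Y$,
\begin{equation}\label{sharp}
|\cR(Y)-\cR^\sharp(Y)|\ls\kappa^2|Z| .
\end{equation}
Part (i) follows from \eqref{sharp}, \eqref{cost} and Proposition \ref{london} with $B=A$ and $\delta=0$.

For (ii) let $A_t=\{z\in\LL:a(z)>t\}$. On $\LL$ the function $a$ is an average of translates of $1_A$, so $\int_0^1|\partial A_t|\,dt\leq|\partial A|$. On states that are neutral in the collar, $H^\sharp_{1+\delta\bar a}$ is the average over $t$ of the operators with the sharp weights $1+\delta1_{A_t}$. Hence, in a ground state of $H$,
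\[
E(Y)+\delta\lan H^a\ran\geq\int_0^1\cE_{1+\delta1_{A_t}}(Y)\,dt-C\kappa^2|Z| .
\]
Apply Proposition \ref{london} to the integrand. Apply it also, with $\delta=0$ and \eqref{sharp}, to $E(Y)$. The two choices $\delta=\pm R^{-1/4}$ give
\begin{equation}\label{smooth}
\lan H^a\ran-\ell_Y(\bar a)=\int_0^1\cR^\sharp(Y\cap A_t)\,dt+O(R^{-25/4}\|\partial A\|).
\end{equation}

The same argument applies directly to sharp weights in the confined model. Let $r^\infty_z$ be the expectation of $H_{1_{\{z\}}}[\Gamma^d]-\ell_Y(1_{\{z\}})$ in its ground state, where $1_{\{z\}}$ is the indicator of the cell of $z$. Then, for all finite $B$,
\begin{equation}\label{conf}
\sum_{z\in B}r_z^\infty=\cR^\infty(Y\cap B)+O(R^{-25/4}|\partial B|).
\end{equation}
Now use Proposition \ref{london} with $\delta=0$ to cut $Y\cap A$ along $\partial A_t$, and to cut $Y\cap A_t$ along $\partial A$. The sets $A\setminus A_t$ and $A_t\setminus A$ lie in $Z_{1/2}$, so \eqref{conf} gives
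\[
\cR^\sharp(Y\cap A)-\cR^\sharp(Y\cap A_t)=\sum_z(1_A-1_{A_t})(z)\,r_z^\infty+O\big(R^{-25/4}(|\partial A|+|\partial A_t|)\big).
\]
Combining this with \eqref{smooth} and \eqref{sharp}, we find that $\cR(Y\cap A)$ equals
\[
\lan H^a\ran-\ell_Y(\bar a)+\sum_z(1_A-a)(z)\,r^\infty_z
\]
up to the stated error. This expression is linear in $1_A$, and its value for $A=\{z\}$ defines $r_z$. The estimate for $A=\{z\}$ bounds $r_z$ uniformly in $\mathfrak B$. We may therefore let $\mathfrak B$ increase along a subsequence, and (ii) follows.

For (iii) let $A$ be a checkerboard subset of $\Lambda_L$. Then $\cR^\sharp(Y)=\cR^\infty(Y)$. A single confined atom has remainder $O(\kappa^2)$, so \eqref{conf} gives $|r_z^\infty|\ls R^{-25/4}$. With \eqref{sharp} this proves the first estimate.

It remains to restore neutrality. Here constants may depend on $R$. For $A=\Lambda_L$ the number $\cE_1(Y)$ does not depend on $\mathfrak B$ once $\mathfrak B\supset Z$. By \eqref{sharp} we may thus take $\mathfrak B$ of side $O(L)$, at the cost $O(L^2)$. Let a ground state have $N$ electrons, and let $M=|Y|$. Averaging $\Phi_0$ over a shell surrounding $\mathfrak B$, Proposition \ref{pot} gives $|N-M|\ls L$. If $N\leq M$, add electrons at infinity. If $M\leq L^2$, use $W(Y)\leq CM$ and the stability of matter, $E_N\geq-C(N+M)$ \cite{LS}.

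Otherwise discard $N-M$ electrons at random, and put $s=1-M/N\ls L/N$. Let $K$, $V_{\rm en}$, $V_{\rm ee}$ be the kinetic, attractive and electron--electron energies. The energy increases by at most
\[
-s(K+V_{\rm en}+2V_{\rm ee})+s^2V_{\rm ee}.
\]
The sum $-V_{\rm en}-2V_{\rm ee}$ is the total potential at the electrons. By Proposition \ref{pot} and \eqref{mean} below, it is at most $K+CL^3$. Also $V_{\rm ee}\ls NL^2$, because $-\Delta-\sum_y|x-y|^{-1}\geq-CL^2$. The cost is therefore $O(L^4/N)=O(L^2)$.
\end{proof}

\section{Proof of Proposition \ref{pot} and of Lemma \ref{compare}}\label{sec:pot}

\subsection{Proof of Proposition \ref{pot}}

Write $\Phi=\Phi_m$ and $\cH=H_m-E^m(Y)\geq0$. Let $g$ be a radial probability density supported in $B_1$ with $\sqrt g$ smooth. Put $\varphi=g*\Phi$ and
\[
\Omega(z)=1+N(z)+\|\Phi\|_{L^2(B_1(z))}.
\]
For a radial probability density $\varrho$ the function $v_\varrho=|x|^{-1}-\varrho*|x|^{-1}$ is nonnegative and vanishes outside the smallest ball about $0$ supporting $\varrho$. Poisson's equation gives
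\begin{equation}\label{mean}
\Phi=\varrho*\Phi+v_\varrho*\big(n-m\Phi/4\pi\big).
\end{equation}

Let $K\geq1$ be a constant to be chosen, and assume $K\kappa_0^2\leq1$. Let $\Lambda\geq0$ be the smallest number such that $\Omega(z)\leq\Lambda+K\cH$ for all $z$. It is finite, because the kinetic energy in $\mathfrak B$ grows faster than the particle number. Put $\cM=\Lambda+K(1+\cH)$. We shall show that $\Lambda\ls1$.

Below, $\E$ is the average over an outcome at fixed $X$, and the outcome $\emptyset$ contributes zero. If a point $\xi$ is chosen symmetrically in the electrons, with information $I$, then \eqref{IMS} gives
\begin{equation}\label{select}
\E\,\Omega(\xi)\leq\Lambda+K(\cH+I).
\end{equation}

Suppose that an electron $a$ is chosen together with a point $\xi\in B_1(x_a)$, with $I\ls1$. The other electrons have energy at least $E^m(Y)$. Apply \eqref{mean} to the potential felt by electron $a$, with $\varrho=g$ or $\varrho=g*g$, and control the nearby proton by $-\Delta-|x|^{-1}\geq-\frac14$. With \eqref{IMS} and \eqref{select} we obtain
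\begin{equation}\label{remove}
\E\Big[\sum_{a'\neq a}v_\varrho(x_a-x_{a'})-(\varrho*\Phi)(x_a)\Big]\leq C(1+\cH+\kappa_0^2\cM).
\end{equation}

\paragraph{Upper bound on the potential.}
Use \eqref{BM} with starting density $g(\cdot-z)$ and the single rate
\[
V(\xi)=v_0\,\vartheta\big(\operatorname{dist}(\xi,X)\big)^2\,1\big(B_1(\xi)\subset\mathfrak B\big).
\]
Here $\vartheta$ increases linearly from $0$ to $1$ on $[2,3]$ and is constant elsewhere, and $v_0$ is a small constant. Put $U=\sum_au(x_a)$. By Harnack's inequality $\int u\,1(\operatorname{dist}(\xi,X)\leq3)\ls U$, so $I\ls v_0U$. Since $-\Delta u\leq g(\cdot-z)$, averaging over the balls $B_{R/2}(y)$ gives
\[
\sum_{y\in Y}u(y)\ls1+R^{-3}\int_{\bigcup_yB_{R/2}(y)}u\ls1+R^{-3}(v_0^{-1}+U).
\]
Given the outcome $\xi$, the ball $B_2(\xi)$ contains no electron. We can then add an electron with wave function $\sqrt{g(\cdot-\xi)}$, so $\varphi(\xi)\leq C+\cH$ on such states. By \eqref{mean},
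\[
\Phi(\xi)\leq\varphi(\xi)+\sum_yv_g(\xi-y)+C\kappa_0^2\Omega(\xi).
\]
Insert these bounds in \eqref{green}, and use \eqref{IMS} and \eqref{select}. This gives
\[
\varphi(z)\leq C(1+\cH+\kappa_0^2\cM)+CI+C\sum_yu(y)-4\pi U .
\]
For small $v_0$ and large $R$ the last term absorbs the other multiples of $U$. Hence
\begin{equation}\label{upper}
\varphi(z)\leq C(1+\cH+\kappa_0^2\cM).
\end{equation}

\paragraph{The density.}
Choose electron $a$ with probability $e^{-|x_a-z|}/(1+N(z))$, and then $\xi$ with density $g(\xi-x_a)$. The information is bounded. Use \eqref{remove} with $\varrho=g*g$. The average of $(\varrho*\Phi)(x_a)$ is $\E\,\varphi(\xi)$, to which \eqref{upper} applies. Divide space into small cubes on which $v_\varrho\geq c$ for every pair of points. The Cauchy--Schwarz inequality shows that the first term in \eqref{remove} is at least $cN(z)-C$. Therefore
\begin{equation}\label{density}
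N(z)\leq C(1+\cH+\kappa_0^2\cM).
\end{equation}

\paragraph{Lower bound on the potential.}
Let $1\ll r\leq\kappa_0^{-1}$ and $g_r=r^{-3}g(\cdot/r)$. Use \eqref{BM} with starting density $g_r(\cdot-z)$ and rates
\[
V_a(\xi)=r^{-2}g(\xi-x_a)/N(x_a).
\]
We have $m+\sum_aV_a\ls r^{-2}$, and $g_r(\cdot-z)\ls r^{-2}u$. Harnack's inequality and the gradient estimate on scale $r$ therefore give $|\nabla u|\ls u/r$. The probability of the mark $a$ is comparable to $r^{-2}u(x_a)/N(x_a)$. It follows that $I\ls1$ and $\sum_au(x_a)\ls r^2\,\E N(\xi)$. Given $a$, the point $\xi$ has density $g(\xi-x_a)(1+O(1/r))$. Thus \eqref{green} yields
\[
-(g_r*\Phi)(z)\leq-\E\,\varphi(x_a)+\frac Cr\,\E\|\Phi\|_{L^2(B_2(\xi))}+Cr^2\,\E N(\xi).
\]
We bound the three terms by \eqref{remove}, \eqref{select} and \eqref{density}. We then pass from $g_r*\Phi$ to $\varphi$ by \eqref{mean} and \eqref{density}. Together with \eqref{upper} this gives
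\begin{equation}\label{both}
\pm\varphi(z)\leq C_r(1+\cH)+(C/r+C_r\kappa_0^2)\cM .
\end{equation}

\paragraph{Conclusion.}
The function $G_mg(\cdot-z)$ has bounded energy $\int(|\nabla\cdot|^2+m|\cdot|^2)$. By local elliptic estimates,
\begin{equation}\label{grad}
\sum_a|\nabla_a\varphi(z)|^2\leq\sum_{x\in\Z^3}c_xN(x),\qquad \sum_xc_x\ls1,
\end{equation}
with $c_x\geq0$ independent of $X$. Choose a sign by a smooth partition of unity in the variable $\varphi(z)$, so that it is the sign of $\varphi(z)$ whenever $|\varphi(z)|\geq1$. By \eqref{grad} and \eqref{density}, this choice has $I\ls1+\cH+\kappa_0^2\cM$, and so $KI\ls\cM$. Hence \eqref{both} holds for $|\varphi(z)|$. By \eqref{mean} with $\varrho=g*g$, and \eqref{density}, it also holds for $\Omega(z)$.

Now fix $r$ so that $C/r\leq\frac14$, put $K=4C_r$, and take $\kappa_0$ so small that $C_r\kappa_0^2\leq\frac14$. We obtain $\Omega(z)\leq C+\Lambda/2+K\cH$. Thus $\Lambda\ls1$.

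Finally let $\Psi$ be a ground state, and apply $\Omega(z)\leq C(1+\cH)$ to $F\Psi$. This gives
\[
\lan F^2\Omega(z)\ran\ls\lan F^2\ran+\sum_a\lan|\nabla_aF|^2\ran .
\]
The choices $F=1$, $F=N(z)$ and $F=\varphi(z)$ show, with \eqref{grad}, that $N(z)$ and $\varphi(z)$ have bounded third moments. By \eqref{mean}, $\sup_z\lan\Omega(z)^2\ran\leq C+C\kappa_0^4\sup_z\lan\Omega(z)^2\ran$. The proposition follows. \qed

\subsection{Proof of Lemma \ref{compare}}

Now $m=\kappa^21_Z$. Put
\[
\Xi=|Z|+\int_Z\Phi_m^2,\qquad \mathfrak q(u,u')=\int(\nabla u\cdot\nabla u'+muu').
\]
We have $\partial_tH_{tm}=-\frac1{8\pi}\int m\Phi_{tm}^2$. Proposition \ref{pot} therefore gives $E^{2m}\geq E-C\kappa^2|Z|$. Since $0\leq\sqrt m\,G_m\sqrt m\leq4\pi$, the resolvent identity gives, in $L^2(Z)$, the bounds $\|\Phi_m\|\leq\|\Phi_0\|$ and $\|\Phi_m\|\leq2\|\Phi_{tm}\|$ for $1\leq t\leq2$. Consequently
\begin{equation}\label{Xi}
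\Xi\leq|Z|+C\kappa^{-2}(H_m-E^{2m}),\qquad \lan\Xi\ran\ls|Z|\ \text{ in a ground state of }H .
\end{equation}
Next,
\[
G_m(an)=a\Phi_m+\frac1{4\pi}G_m\big(2\dv(\Phi_m\nabla a)-\Phi_m\Delta a\big).
\]
The derivatives of $a$ are supported in $Z$, and $D\gg\kappa^{-1}$. The energy estimate for the last term gives
\begin{equation}\label{Gan}
\|G_m(an)\|_{L^2(Z)}\ls\|\Phi_m\|_{L^2(Z)} .
\end{equation}

We claim that, for $\beta=1$ and $\beta=\bar a$, pointwise in $X$,
\begin{equation}\label{negl}
|\lan\beta n,(G_m-G^\sharp)n\ran|\leq\tn\,\Xi .
\end{equation}
Write $n=n_1+n_2$, where $n_1$ is the part in $Z_4$. Testing Poisson's equation with bump functions shows that the sum of the squared particle numbers of the cells of $Z_5$ is at most $R^C\Xi$. The same bound holds for $\|G_m(\beta n_i)\|^2_{L^2(Z)}$. For charges $n'$ in $Z_4$ this follows from
\[
G_mn'=v_g*n'+G_m\big(g*n'-m\,(v_g*n')/4\pi\big),
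\]
and for $n_2$ it then follows from \eqref{Gan} by subtraction.

For $n'=\beta n_i$ the function $G_mn'-\Gamma*(1_{Z_5}n')$ solves $(-\Delta+\kappa^2)u=0$ in $Z_5$. By the mean value formula and $\kappa D=R^{1/4}$, the sum of its squared suprema over the cells of $Z_4$ is $\tn\Xi$. Since $\kappa d=R^{1/20}$, we may also replace $\Gamma$ by $\Gamma^d$. This handles all terms in \eqref{negl} that contain $n_1$.

For the remaining term let $u=G_mn_2$ and $u'=u-G^{\rm D}n_2$. By the same decay, $\|u\|^2_{H^1(Z_2)}\leq\tn\Xi$. The function $u'$ minimizes $\mathfrak q$ among the extensions of $u|_{Z_1}$, so $\mathfrak q(u',u')\leq\tn\Xi$. Let $\chi$ be a cutoff that vanishes on $Z_1$ and equals $1$ outside $Z_2$. The weight $\beta$ is locally constant outside $Z_1$, so Green's identity gives
\[
4\pi\lan\beta n_2,u'\ran=\int\beta\,\nabla\chi\cdot(u'\nabla u-u\nabla u') .
\]
This proves \eqref{negl}.

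The first two assertions of the lemma follow from \eqref{Xi}, \eqref{negl} and $H_m\leq H$. For the third, note that
\[
H^a-H_{\bar a}[G_m]=\frac1{8\pi}\int m\,\Phi_0\,G_m(an)+\frac12\lan(a-\bar a)n,(G_m-\Gamma)n\ran .
\]
The first term has expectation $O(\kappa^2|Z|)$, by \eqref{Gan} and Proposition \ref{pot}. In the second, $a-\bar a$ is supported in $Z_1$. Its expectation is $\tn|Z|$, by the decay estimate above and the bound on $\lan N(z)^2\ran$. Now use \eqref{negl}. \qed

\section{Proof of Proposition \ref{london}}\label{sec:london}

\subsection{Weakly coupled atoms}

Consider finitely many atoms $i$, each a tensor factor, and an arbitrary further factor called the environment. Let $h_i\geq0$ have a simple zero eigenvalue, with eigenvector $\phi_i$ and a gap at least $c$. Let $P_i$ project onto $\phi_i$, and put $Q_i=1-P_i$. An operator $O$ is \emph{centred in $i$} if $P_iOP_i=0$. Let
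\begin{equation}\label{abstract}
\mathsf H=\sum_i\alpha_ih_i+\sum_{i<j}W_{ij}+\sum_iV_i+H_{\rm env},\qquad \tfrac12\leq\alpha_i\leq2 .
\end{equation}
Here $W_{ij}$ acts on $i,j$ and is centred in both, and $\sum_j\|W_{ij}\|\leq\eps$. The operator $V_i$ acts on $i$ and the environment and is centred in $i$. Put $\gamma_i=\|V_i\|$. Call $i$ \emph{quiet} if $\gamma_j\leq\eps^2$ for $j=i$ and for all $j$ with $W_{ij}\neq0$. Expectations below are taken in any ground state $\Psi$ of $\mathsf H$, with energy $\mathsf E$. No gap of $\mathsf H$ is assumed.

\begin{lemma}\label{atoms}
(a) If $O$ acts on $i$ and is centred, then
\[
|\lan O\ran|\ls\|O\|\Big(\eps^2+\gamma_i+\sum_j\|W_{ij}\|\gamma_j\Big).
\]
(b) If $O$ is centred in $i$ and in $j\neq i$, and $\gamma_i,\gamma_j\leq\eps$, then $|\lan O\ran|\ls\|O\|(\eps^2+\|W_{ij}\|)$.

\noindent(c) If $O=O^*$ acts on two quiet atoms $i,j$ and is centred in both, then
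\[
\lan O\ran=-2\operatorname{Re}\lan O\phi_i\phi_j,(\alpha_ih_i+\alpha_jh_j)^{-1}W_{ij}\phi_i\phi_j\ran+O(\eps^2\|O\|).
\]
(d) Let $S$ and $S'$ be sums of $k$ and $k'$ centred one-atom operators of norm at most one, all on different quiet atoms. Then
\[
|\lan SS'\ran|\ls(\eps\sqrt k+\eps^2k)(\sqrt{k'}+\eps^2k').
\]
\end{lemma}

\begin{proof}
Put $a_i=\|Q_i\Psi\|$ and $a_{ij}=\|Q_iQ_j\Psi\|$. Deleting atom $i$ from $\mathsf H$ does not lower the ground state energy, as one sees by putting it back in the state $\phi_i$. So $\mathsf H-\mathsf E\geq c$ on the range of $Q_i$ if $\gamma_i$ is small. Take the inner product of $(\mathsf H-\mathsf E)\Psi=0$ with $Q_i\Psi$. This gives $a_i\ls\eps+\gamma_i$, which is trivially true when $\gamma_i$ is not small. In the same way, if $\gamma_i,\gamma_j\leq\eps$,
\[
a_{ij}\ls\eps(a_i+a_j)+\|W_{ij}\|\ls\eps^2+\|W_{ij}\| .
\]
Inserting $P+Q$ for both atoms on both sides of $O$ gives $|\lan O\ran|\ls\|O\|(a_ia_j+a_{ij})$. This proves (b).

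For (a) use $\lan[\mathsf H,F]\ran=0$ with $F=P_iOQ_i(\alpha_ih_i)^{-1}$. It gives
\[
\lan P_iOQ_i\ran=\lan[V_i,F]\ran+\sum_j\lan[W_{ij},F]\ran .
\]
The $j$-th term is centred in $j$, so it is $O(\|O\|\,\|W_{ij}\|a_j)$. Also $|\lan Q_iOQ_i\ran|\leq\|O\|a_i^2\ls\|O\|(\eps^2+\gamma_i)$. This proves (a).

For (c) we have $\lan O\ran=2\operatorname{Re}\lan P_iP_jOQ_iQ_j\ran+O(\eps^2\|O\|)$. Use the same identity with
\[
F=P_iP_jOQ_iQ_j(\alpha_ih_i+\alpha_jh_j)^{-1}.
\]
The term $\lan[W_{ij},F]\ran$ differs from its value in $\phi_i\phi_j$ by $O(\eps\|W_{ij}\|\,\|O\|)$, and this value gives the main term. For $l\neq i,j$ the commutator $[W_{il},F]$ is centred in $j$ and $l$, so (b) applies; likewise for $[W_{jl},F]$. The commutators with $V_i$ and $V_j$ have norm $O(\eps^2\|O\|)$.

For (d) write $S=\sum_iO_i=S_-+S_++S_0$, with summands $P_iO_iQ_i$, $Q_iO_iP_i$ and $Q_iO_iQ_i$ respectively. Let $S_-(t)=\sum_iF_i(t)$, where $F_i(t)=P_iO_iQ_ie^{-t\alpha_ih_i}$. Differentiating $e^{-t(\mathsf H-\mathsf E)}S_-(t)\Psi$ gives a pull-through formula (compare \cite{Fr}):
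\[
S_-\Psi=\int_0^\infty e^{-t(\mathsf H-\mathsf E)}\Big(\sum_{i,j}[W_{ij},F_i(t)]+\sum_i[V_i,F_i(t)]\Big)\Psi\,dt .
\]
Expand the squared norm of the first sum applied to $\Psi$. For disjoint pairs $\{i,j\}$ and $\{i',j'\}$ use (b) in $j,j'$. For overlapping pairs use the operator norms. The result is $O(e^{-ct}(\eps^2k+\eps^4k^2))$. Hence
\[
\|S_-\Psi\|\ls\eps\sqrt k+\eps^2k .
\]
The same bound holds for $S_+^*\Psi$. It holds for $S_0\Psi$ and $S_0^*\Psi$ by the estimates on $a_i$ and $a_{ij}$. Since $\|[S_\pm^*,S_\pm]\|\ls k$, both $\|S\Psi\|$ and $\|S^*\Psi\|$ are $O(\sqrt k+\eps^2k)$, and similarly for $S'$. As $S'$ commutes with $S_\pm$ and $S_0$, the Cauchy--Schwarz inequality gives (d).
\end{proof}

\subsection{The energy of a cut}

Let $h_i$ be the Hamiltonian of one atom at $y_i$, confined to $B_b(y_i)$ and with kernel $\Gamma$, minus its ground state energy. This energy is $e_0+O(\kappa^2)$. The potential differs from the Coulomb one by $O(\kappa^2b)$, and the ground state is radial. We regard the spins as part of the environment.

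Averaging $\Gamma$ over the radial density $\phi_i^2$ multiplies it, outside $B_b$, by $1+O(\kappa^2)$. For $\Gamma^d$ there is an additional error $\tn$. Thus an atom in its ground state acts as a point charge of size $O(\kappa^2)$. The interaction of two atoms at distance $\rho\leq d+2b$ is therefore the sum of
\begin{itemize}
\item an operator $U_{ij}$ centred in both atoms, which is the dipole--dipole term of $\Gamma^d$ up to $O(\lgr\rho^{-4})$, and has norm $O(b^2\rho^{-3})$;
\item centred one-atom operators of norm $O(\kappa^2b\rho^{-2})$;
\item a constant $O(\kappa^4/\rho)$.
\end{itemize}
For each atom the one-atom terms sum to $O(\kappa^2bdR^{-3})\ll\eps^2$.

Multiply the interaction between $Y\cap B$ and $Y\setminus B$ by $\lambda\in[0,1]$. Only confined atoms within distance $d+2b$ of $\partial B$ are involved, because $G^{\rm D}$ does not couple the two sides. At $\lambda=0$ the ground state energy is $(1+\delta)\cE_1(Y\cap B)+\cE_1(Y\setminus B)$. For every $\lambda$ the Hamiltonian has the form \eqref{abstract}, if we take as atoms those in $Z_{3/4}$. All atoms involved in the cut are quiet.

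We compute the derivative in $\lambda$, which is the expectation of the interaction across the cut. Measure separations $z=(y_i-y_j)/R$ in lattice units. There are at most $C|z|\,|\partial B|$ pairs across the cut with a given $z$, and $|z|\ls R^{39/5}$. All errors below are stated per bond of $\partial B$.

The constants contribute $O(R^{-12})$. By Lemma \ref{atoms}(a), the one-atom terms contribute $O(R^{-9})$.

Split the terms $U_{ij}$ by a smooth dyadic partition of unity in $z$. For $|z|\ls R$ use Lemma \ref{atoms}(c), with $W_{ij}=\lambda(1+\delta/2)U_{ij}$. The errors add up to $O(\lgr R^{-8})$. The dipole term is symmetric under exchange of the two atoms. Expanding the resolvent about $(1+\delta/2)(h_i+h_j)$, the term of first order in $\delta$ therefore vanishes for it, and
\[
\lan U_{ij}\phi_i\phi_j,((1+\delta)h_i+h_j)^{-1}U_{ij}\phi_i\phi_j\ran
=\frac{\sigma}{(1+\delta/2)|y_i-y_j|^6}\big(1+O(\delta^2+\lgr/R)\big).
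\]

For $|z|\gtrsim R$ the terms beyond the dipole approximation contribute $O(\lgr R^{-10})$, by Lemma \ref{atoms}(b). Consider the dipole term at a dyadic scale $t$, where $R\ls t\ls R^{39/5}$. Its coefficient is a smooth function of $z$, whose Fourier transform has $L^1$ norm $O(R^{-3}t^{-3})$. Divide the lattice into cubes of side $t$. For each pair of nearby cubes, Fourier inversion expresses the interaction as an integral of products $SS'$ as in Lemma \ref{atoms}(d), with one factor on each side of the cut.

Let $s$ be the number of bonds of $\partial B$ in a surrounding cube of side $Ct$. By the relative isoperimetric inequality, the smaller side has $k$ sites in this cube, with $k^{2/3}\ls s$ and $k\ls ts$. The contribution of the pair of cubes is thus at most
\[
\lgr R^{-3}t^{-3}(\eps\sqrt k+\eps^2k)(t^{3/2}+\eps^2t^3)\leq\lgr R^{-3}(\eps t^{-3/2}+\eps^2+\eps^4t)\,s .
\]
Summing over cubes and scales gives $O(\lgr R^{-36/5})$. The tail $|z|\gtrsim R$ of the London sum is $O(R^{-8})$.

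Altogether the derivative is
\[
-2\lambda\Big(1+\frac\delta2\Big)\sum_{y\in Y\cap B}\ \sum_{y'\in Y\setminus B}\frac\sigma{|y-y'|^6}+O\big((\delta^2+R^{-1/2})R^{-6}|\partial B|\big).
\]
Integration over $\lambda$ proves the proposition. The proof for the confined model is identical. \qed

\section{Proof of Proposition \ref{ions}}\label{sec:ions}

Let $\Psi$ be a ground state of $H$. We remove the ions from a zone around the cut. This gains energy inside the zone and may cost energy near its boundary. A suitable zone is then found by a hole-filling argument in the manner of Widman \cite{Wi}.

\paragraph{Labels.}
For $z\in Y$ let
\[
\vartheta_z(x)=\tfrac\pi2\min\{1,e^{(|x-z|-b)/\sqrt b}\},
\]
and let $\vartheta_z=\pi/2$ for $z\in\LL\setminus Y$. Draw $X$ from $|\Psi|^2$. Independently, give an electron at $x$ the label $(z,\text{inner})$ with probability $\pi_z\cos^2\vartheta_z$, and the label $(z,\text{outer})$ with probability $\pi_z\sin^2\vartheta_z$.

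A site $z$ is \emph{regular} if it has no outer electron and exactly $1_Y(z)$ inner electrons. A regular atom has one electron in $B_b(z)$ and no other within distance $R/3$. For an irregular site with $N_z$ electrons put $\cN_z=1+N_z+N_z^2/R$. For a regular site put $\cN_z=0$.

Consider the protons and electrons of all irregular sites in $Z_3$. Smear each of their charges uniformly over a ball of radius $R/10$, normalized so that its Yukawa potential outside the ball is unchanged. Call the smeared charges $\tau_p$, and put
\[
\tau=\sum_p\tau_p,\qquad u=\Gamma*\tau,\qquad \mathfrak e(u)=|\nabla u|^2+\kappa^2u^2 .
\]
For $1\leq j\leq R^{1/10}$ let $\cZ^j\subset Z_2$ be the $5jd$-neighbourhood of $Z_1$. With $\E$ now denoting the full expectation, define
\[
\mathcal X_j=\E\Big[\sum_{z\in\cZ^j}\cN_z+\int_{\cZ^j}\mathfrak e(u)\Big].
\]
Proposition \ref{pot} gives $\mathcal X_j\leq R^C|Z|$. It also shows that interchanging $\Gamma$ and $\Gamma^d$ for these charges causes errors $\tn|Z|$. We suppress such errors until the end.

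\paragraph{Clearing the irregular sites.}
Fix $j$. Let $0\leq k\leq1$ vanish on $\cZ^j$, equal $1$ at distance $d/2$ or more from it, and satisfy $|\nabla k|\ls1/d$. Independently declare each irregular site $z$ \emph{cleared} with probability $1-k(z)$.

Apply \eqref{IMS} with the following outcome: the numbers of inner and outer electrons of all sites in $\cZ^{j+1}$, the set of cleared sites, and the electrons belonging to each cleared site. Since $|\nabla\vartheta_z|^2\ls b^{-1}\sin^2\vartheta_z$, the localization error is $O(b^{-1}\mathcal X_{j+2})$. Each localized function is antisymmetric in the electrons that are not cleared. On it we write
\[
H_\alpha^\sharp=H_{\rm rest}+H_{\rm cl}+\sum_iO_i .
\]
Here $H_{\rm rest}$ is the Hamiltonian without the particles of the cleared sites. The term $H_{\rm cl}$ is the energy of those particles, including their interaction with the other irregular sites. The term $O_i$ is their interaction with the regular atom $i$. There are no other terms, because the range is $d$.

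We need one estimate on fields. Let $\beta$ be one of $\alpha$, $k$, $\alpha k$. Let $\beta_p$ be the corresponding weight of particle $p$, with $\alpha$ evaluated at $x_p$ and $k$ at its site. Then $\Gamma*\sum_p\beta_p\tau_p=\beta u+u_\beta$, where
\begin{equation}\label{comm}
(-\Delta+\kappa^2)u_\beta=4\pi\sum_p(\beta_p-\beta)\tau_p+\dv(u\nabla\beta)+\nabla\beta\cdot\nabla u .
\end{equation}
The right side is supported in $\cZ^{j+1}$. Its first term has squared $L^2$ norm $O(d^{-2}\sum_{z\in\cZ^{j+1}}\cN_z)$. Hence its pairing with any function $u'$ is at most
\begin{equation}\label{pairing}
\frac C{\kappa d}\Big(\sum_{z\in\cZ^{j+1}}\cN_z+\int_{\cZ^{j+1}}\mathfrak e(u)\Big)^{1/2}\Big(\int_{\cZ^{j+1}}\mathfrak e(u')\Big)^{1/2}.
\end{equation}
The charge that is not cleared has conditional mean $\sum_pk_p\tau_p$. Its fluctuation is a sum of independent terms over sites. The expected field energy of the fluctuation is $O(\mathcal X_{j+1}-\mathcal X_j)$, with or without the weight $\alpha$.

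\paragraph{Estimate of $H_{\rm cl}$.}
Replace all pair interactions in $H_{\rm cl}$ by those of the smeared charges. This is exact for a proton and any particle of another site. For two electrons at distance $\rho$, the true repulsion exceeds the smeared one by at least $(\rho^{-1}-C/R)_+$. We keep this excess only within the cleared sites. The smeared self-energies are $O(1/R)$ per particle.

The smeared energy is the weighted Yukawa energy of all irregular charges minus that of the charges not cleared. By \eqref{comm} and \eqref{pairing}, its expectation is at least
\[
\frac1{8\pi}\,\E\int\alpha(1-k^2)\,\mathfrak e(u)-C(\mathcal X_{j+1}-\mathcal X_j)-o(1)\mathcal X_{j+1}.
\]

What remains at a cleared site $z$ is its kinetic energy, the term with $\mu$, the attraction of its own proton and the excess repulsion. We claim that this is at least
\[
\alpha(z)e_01_Y(z)+c\,\cN_z-C\,1\big(z\in Y,\ N_z=1,\ |x-z|<b/2\big),
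\]
where $x$ is the position of the electron when $N_z=1$. The weight varies only by $o(1)$ near $z$, and half of the excess repulsion gives $cN_z^2/R-CN_z/R$. There are four cases.
\begin{itemize}
\item If $z\notin Y$, use $\mu<0$.
\item If $z\in Y$ and $N_z=0$, use $e_0<0$.
\item If $z\in Y$ and $N_z=1$, Hardy's inequality gives $-\Delta-|x|^{-1}+1(|x|<b/2)\geq-2/b$; now use $\mu<0$.
\item If $z\in Y$ and $N_z\geq2$, averaging \eqref{c1} over pairs gives the lower bound $\alpha(z)(c_1-o(1))N_z$.
\end{itemize}
In the exceptional event the electron is an outer one, so that event has probability $O(e^{-\sqrt b})=\tn$. We conclude that
\begin{equation}\label{cleared}
\E\lan H_{\rm cl}\ran\geq\E\sum_{z\in Y\ \rm cleared}\alpha(z)e_0+c\mathcal X_j-C(\mathcal X_{j+1}-\mathcal X_j)-o(1)\mathcal X_{j+1}.
\end{equation}

\paragraph{Estimate of $\sum_iO_i$.}
Fix the outcome and the positions of the cleared electrons. Consider $H_{\rm rest}+t\sum_iO_i$, $0\leq t\leq1$, on the antisymmetric functions supported on configurations compatible with the outcome. Let $E_{\rm rest}$ be its ground state energy at $t=0$. The operator has the form \eqref{abstract}, if we take as atoms the regular atoms within $4d$ of $\cZ^j$. The atoms with $O_i\neq0$, and those coupled to them, interact with no regular atom outside this family. Sums over $i$ below are restricted to these atoms.

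The ground state averages of the $O_i$ add up to at most $C\kappa^2d^2R^{-3}\sum\cN_z=o(1)\sum\cN_z$, where $z$ runs over $\cZ^{j+1}$. Their centred parts $O_i'$ satisfy
\begin{equation}\label{l1}
\sum_i\|O_i'\|\ls b\sum_z\cN_z\sum_i\frac{e^{-\kappa|y_i-z|/2}}{|y_i-z|^2}\ls\frac b{\kappa R^3}\sum_z\cN_z .
\end{equation}

Write $\gamma_i\leq\eps^2+\gamma_i'$, where $\gamma_i'$ is $\|O_i'\|$ plus the norm of the centred interaction of atom $i$ with the irregular sites not cleared. We bound $\gamma_i'$ using the configuration $X$ that was drawn. Any other compatible configuration moves each charge by $O(R)$. So $\gamma_i'$ is at most $Cb$ times the sum of two kinds of terms:
\begin{itemize}
\item the fields at $y_i$ of the cleared charges and of the irregular charges not cleared, each with and without the weight $\alpha$;
\item the sum $\sum_z(1+N_z)R|y_i-z|^{-3}$ over irregular sites within range.
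\end{itemize}
For the fields use the interior estimate in $B_{R/5}(y_i)$, together with \eqref{comm}, \eqref{pairing} and the bound on the fluctuation. For the sum use Young's inequality. We obtain
\begin{equation}\label{l2}
\E\sum_i\gamma_i'^2\leq\lgr R^{-3}\mathcal X_{j+2}.
\end{equation}
By Lemma \ref{atoms}(a), the derivative of the ground state energy in $t$ is bounded by
\[
o(1)\sum_z\cN_z+C\eps^2\sum_i\|O_i'\|+C\sum_i\gamma_i'^2 .
\]
The crucial point is that $\eps^2b/(\kappa R^3)\leq\lgr R^{-1/4}$. Thus \eqref{l1} and \eqref{l2} give
\begin{equation}\label{rest}
\E\Big\lan H_{\rm rest}+\sum_iO_i\Big\ran\geq\E\,E_{\rm rest}-o(1)\mathcal X_{j+2}.
\end{equation}

\paragraph{Conclusion.}
Take a ground state of $H_{\rm rest}$, and put a confined ground state atom at every cleared site of $Y$. The result is neutral in the collar. Each new atom acts as a charge $O(\kappa^2)$, so the new interactions are bounded by $C\kappa^2d^2R^{-3}\sum\cN_z$. Hence
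\[
\cE_\alpha(Y)\leq\E\Big[E_{\rm rest}+\sum_{z\in Y\ \rm cleared}\alpha(z)e_0\Big]+o(1)\mathcal X_{j+2}.
\]
Combining this with \eqref{cleared}, \eqref{rest} and the localization error, we find
\begin{equation}\label{hole}
\lan H^\sharp_\alpha\ran\geq\cE_\alpha(Y)+c\mathcal X_j-C(\mathcal X_{j+2}-\mathcal X_j)-\tn|Z| .
\end{equation}
If $c\mathcal X_j\geq C(\mathcal X_{j+2}-\mathcal X_j)$ for some $j$, we are done. Otherwise $\mathcal X_{j+2}\geq(1+c/C)\mathcal X_j$ for all $j\leq R^{1/10}-2$. Since $\mathcal X_j\leq R^C|Z|$, this forces $\mathcal X_3\leq\tn|Z|$, and we use \eqref{hole} with $j=1$. \qed

\section{Proof of Theorem \ref{main}}\label{sec:cond}

By Theorem \ref{surface}(iii) we may replace $W$ by $W_\mu$ in \eqref{pressure}. Identify $\LL$ with $\Z^3$, and measure energies in units of $\sigma R^{-6}$. Let $\theta$ be the temperature in these units. The errors in Theorem \ref{surface} now carry the factor $\zeta=CR^{-1/4}$. Put
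\[
J_{xy}=|x-y|^{-6},\qquad \mathcal I(Y)=\frac12\sum_{x\in Y,\,y\notin Y}J_{xy}.
\]
The energy, including the chemical potential, is
\[
\mathcal I(Y)+\cR(Y)-\lambda|Y|,\qquad\text{where }\lambda=\nu+\frac12\sum_{z\neq0}|z|^{-6}.
\]
Let $F_L(\lambda)$ be the free energy in $\Lambda_L$. By Theorem \ref{surface}(i), cutting off a cube of side $L$ changes the energy by $O_R(L^2)$. The usual subdivision argument shows that $f(\lambda)=\lim L^{-3}F_L(\lambda)$ exists. From now on $L$ is a multiple of $w$.

The density $-f'$ increases from $0$ to $1$. We may assume that $\eta$ is small. Let $\lambda_-$ be the supremum of the points where $-f'\leq\eta$, and $\lambda_+$ the infimum of those where $-f'\geq1-\eta$. We must show that $\Delta=\lambda_+-\lambda_-$ vanishes. Let $\E$ refer to the Gibbs measure in $\Lambda_L$ at $\lambda=(\lambda_++\lambda_-)/2$. Let $\mathsf S$ denote Shannon entropy.

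\subsection{A free energy inequality}

For $A,Y\subset\Lambda_L$ define
\begin{align}
\mathcal G(A,Y)&=\mathcal I(Y)-\mathcal I(A\setminus Y)-\mathcal I(Y\setminus A)\notag\\
&=\frac12\sum_{x\in A,\,y\notin A}J_{xy}\big[1(1_Y(x)\neq1_Y(y))-1(x\notin Y)-1(y\in Y)\big].\label{gain}
\end{align}

\begin{lemma}\label{basic}
For any set $A\subset\Lambda_L$ that is a function of $Y$,
\[
\E\,\mathcal G(A,Y)+\frac\Delta2\big(\eta L^3-\E|A\triangle Y|\big)\leq\theta\,\mathsf S(A)+C\,\E\big(\eta|\partial A|+\zeta\|\partial A\|\big)+o(L^3).
\]
Here and below $o(L^3)$ refers to $L\to\infty$.
\end{lemma}

\begin{proof}
Condition on the value of $A$, and put $A'=\Lambda_L\setminus A$. The conditioned measure has free energy $F_L(\lambda)-\theta\log\mathbb P(A)$. With expectations and entropies taken in this measure, set
\begin{align*}
F^+(\lambda)&=\E\big[\mathcal I(A\setminus Y)+\cR(Y\cap A)-\lambda|Y\cap A|\big]-\theta\,\mathsf S(Y\cap A),\\
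F^-(\lambda)&=\E\big[\mathcal I(Y\setminus A)+\cR(Y\setminus A)-\lambda|Y\setminus A|\big]-\theta\,\mathsf S(Y\setminus A).
\end{align*}
Subadditivity of entropy and Theorem \ref{surface}(i) give
\begin{equation}\label{split}
F^+(\lambda)+F^-(\lambda)+\E\,\mathcal G(A,Y)\leq F_L(\lambda)-\theta\log\mathbb P(A)+\zeta\|\partial A\| .
\end{equation}
We claim that, up to errors $C(\eta|\partial A|+\zeta\|\partial A\|)+o(L^3)$,
\begin{equation}\label{share}
F^+(\lambda_+)\geq f(\lambda_+)|A|,\qquad F^-(\lambda_-)\geq f(\lambda_-)|A'| .
\end{equation}

To prove the first inequality take $\lambda'>\lambda_+$. Draw $Y'$ independently from the Gibbs measure at $\lambda'$ in a cube of side $L'$ that contains $\Lambda_L$. Use $(Y\cap A)\cup(Y'\cap A')$ as a trial configuration in $\Lambda_L$. The function $\mathcal I$ is subadditive and invariant under taking complements. Hence
\[
F_L(\lambda')\leq F^+(\lambda')+\E\big[\mathcal I(A'\setminus Y')+\cR(Y'\cap A')-\lambda'|Y'\cap A'|\big]-\theta\,\mathsf S(Y'\cap A')+\zeta\|\partial A\|+CL^2 .
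\]
By Theorem \ref{surface}(ii), $\cR(Y'\cap A')\leq\sum_{x\in A'}r_x(Y')+C\zeta\|\partial A'\|$. We translate the numbers $r_x$ together with $Y'$. They are bounded uniformly in $x$ and $Y'$, by (ii) for a single site. Moreover
\[
\mathcal I(A'\setminus Y')\leq\frac12\sum_{x\in A'\setminus Y'}\ \sum_{y\in Y'}J_{xy}+\frac12\sum_{x\in A'\setminus Y'}\ \sum_{y\notin A'}J_{xy}.
\]

Now average over the position of the large cube, and let $L'\to\infty$. In the limit a site is vacant with probability at most $\eta$, so the last double sum contributes at most $C\eta|\partial A'|$. The other energy terms are sums over $x\in A'$ of quantities that do not depend on $A'$. They average to $|A'|$ times the energy per site.

For the entropy we use Shearer's inequality \cite{CGFS}: if every site lies in at least $k$ sets of a family, then the sum of the entropies of the restrictions to these sets is at least $k$ times the total entropy. Apply it to the translates of $A'$. It shows that the average of $\mathsf S(Y'\cap A')$ is asymptotically at least $|A'|$ times the entropy per site. Thus
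\[
F_L(\lambda')\leq F^+(\lambda')+f(\lambda')|A'|+C(\eta|\partial A|+\zeta\|\partial A\|)+O_R(L^2).
\]
Let $\lambda'\downarrow\lambda_+$ to obtain the first inequality in \eqref{share}. The second is proved in the same way, with $\lambda'<\lambda_-$ and the trial configuration $(Y'\cap A)\cup(Y\setminus A)$.

Between $\lambda_-$ and $\lambda_+$ we have $\eta\leq-f'\leq1-\eta$. So \eqref{share} implies, up to the same errors,
\begin{align*}
F^+(\lambda)&\geq f(\lambda)|A|+\tfrac\Delta2\big(\E|Y\cap A|-(1-\eta)|A|\big),\\
F^-(\lambda)&\geq f(\lambda)|A'|+\tfrac\Delta2\big(\eta|A'|-\E|Y\setminus A|\big).
\end{align*}
Insert these bounds in \eqref{split} and average over $A$.
\end{proof}

Distances are now taken in the maximum norm. Call a bond of $\partial A$ \emph{faulty} if $A\triangle Y$ has a site within distance $K$ of it. In \eqref{gain} the bracket is $1$ if $x\in Y$ and $y\notin Y$, and $-1$ otherwise. Pairs at distance more than $K/2$ have total weight $O(K^{-2}|\partial A|)$. We fix $K$ so large that
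\begin{equation}\label{peierls}
\mathcal G(A,Y)\geq\tfrac13|\partial A|-C\,\#\{\text{faulty bonds}\}.
\end{equation}

\subsection{Contours up to the size of a block}

Link two bonds of $\partial Y$ if their distance is at most $4K$, and call the resulting components contours. Each contour $\gamma$ is the boundary of a finite set, its interior. The interior lies in the bounding box of $\gamma$ and has at most $C(1+\operatorname{diam}\gamma)|\gamma|$ sites. The set $Y$ is the symmetric difference of all interiors.

Let $Y_k$ be the symmetric difference of the interiors of the contours of diameter at least $k$. Then
\begin{equation}\label{volume}
|Y\triangle Y_k|\ls\sum_{j<k}|\partial Y_j| .
\end{equation}
No bond of $\partial Y_k$ is faulty. Indeed, the $2K$-neighbourhood of a retained contour is connected and contains no bond of an erased contour. It is too large to lie in the interior of an erased contour, so it lies outside.

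There are at most $C^s$ contours with $s$ bonds through a given bond. For a large constant $\mathfrak a$, Gibbs' inequality therefore gives
\[
\mathsf S(Y_k)\leq\mathfrak a\,\E|\partial Y_k|+\log\sum_{A}e^{-\mathfrak a|\partial A|}\leq\mathfrak a\,\E|\partial Y_k|+Ce^{-k}L^3,
\]
where $A$ runs over the possible values of $Y_k$. Also $\|\partial Y_k\|\leq|\partial Y_k|+CL^3/w$. For small $\eta,\theta,\zeta$, Lemma \ref{basic} and \eqref{peierls} yield
\[
\tfrac14\E|\partial Y_k|+\tfrac\Delta2\big(\eta L^3-\E|Y\triangle Y_k|\big)\leq C(\theta e^{-k}+\zeta/w)L^3+o(L^3).
\]
Assume that $\theta+\zeta$ is small compared with $\eta$, and argue by induction on $k$, starting from $Y_0=Y$. By \eqref{volume} the second term on the left stays nonnegative for $k\leq w$. We obtain, for large $L$,
\begin{equation}\label{stage1}
\E|Y\triangle Y_w|+w\,\E|\partial Y_w|\ls(\theta+\zeta)L^3 .
\end{equation}

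\subsection{Large contours}

A long thin contour can have $\|\partial A\|\gg|\partial A|$. We therefore cut off the thin parts. Let $\upsilon>0$ be a small constant. Call a block \emph{bad} if the cube of $7^3$ blocks around it contains at least $\upsilon w^2$ bonds of $\partial Y_w$. For a block that is not bad, the isoperimetric inequality shows that $1_{Y_w}$ is constant on that cube, except at $O(\upsilon^{3/2}w^3)$ sites.

Let $P$ be the union of the blocks in which $Y_w$ occupies more than half of the sites. If two adjacent blocks lie on different sides of $\partial P$, both are bad. By Poincar\'e's inequality, $|P\triangle Y_w|\ls w|\partial Y_w|$.

Link bad blocks whose distance is at most $12$ blocks. Let $G_n$ be the set of bad blocks in components of diameter at least $n$, measured in blocks. Erase the parts of $\partial P$ that belong to the other components, and call the resulting set $P_n$. As before, $P_n=P$ within five blocks of $G_n$, and
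\begin{equation}\label{volume2}
|P\triangle P_n|\ls w^3\sum_{j<n}|G_j| .
\end{equation}

Let $\mathcal U$ be the set of sites within distance $t$ of the blocks of $G_n$, where $t$ lies in the middle third of $[3w,4w]$. The blocks met by $\partial\mathcal U$ are not bad. We can therefore choose $t$ so that only $O(\upsilon^{3/2}w^2|G_n|)$ sites of $Y_w\triangle P_n$ lie within distance $4K$ of $\partial\mathcal U$. Define
\[
A_n=(Y_w\cap\mathcal U)\cup(P_n\setminus\mathcal U).
\]
Its boundary lies in $\mathcal U$ or on $\partial\mathcal U$. It has at least $c\upsilon w^2|G_n|$ bonds, of which $O(\upsilon^{3/2}w^2|G_n|)$ are faulty. Fix $\upsilon$ small, and from now on let constants depend on it. Then
\[
\mathcal G(A_n,Y)\geq\tfrac14|\partial A_n|,\qquad w^2|G_n|+\|\partial A_n\|\ls|\partial A_n| .
\]

To estimate the entropy, specify first $G_n$ and $t$, and then $\partial A_n$. Each linked component of $\partial A_n$ either comes within distance $CK$ of $\partial\mathcal U$, or is a contour of diameter at least $w$ inside $\mathcal U$. For given $G_n$ and $t$, the sum of $e^{-\mathfrak a|\partial A_n|}$ is therefore at most $e^{Cw^2|G_n|}$. The sum of $e^{-\mathfrak a|G_n|}$ over the possible $G_n$ is at most $\exp(Ce^{-n}L^3/w^3)$. Hence
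\[
\mathsf S(A_n)\ls\E|\partial A_n|+e^{-n}L^3/w^3+\log w .
\]
For small $\eta,\theta,\zeta$, Lemma \ref{basic} now gives
\begin{equation}\label{final}
c\,w^2\,\E|G_n|+\tfrac\Delta2\big(\eta L^3-\E|A_n\triangle Y|\big)\leq C\theta e^{-n}L^3/w^3+o(L^3).
\end{equation}
On the other hand, by \eqref{stage1} and \eqref{volume2},
\[
\E|A_n\triangle Y|\ls(\theta+\zeta)L^3+w^3\sum_{j<n}\E|G_j| .
\]
By induction on $n$, these two estimates show that $\E|A_n\triangle Y|\leq\eta L^3/2$ for each fixed $n$ and all large $L$. Letting $L\to\infty$ in \eqref{final}, we find $\eta\Delta\ls\theta e^{-n}$ for every $n$. Hence $\Delta=0$, and the density jumps at $\lambda_c=\lambda_+=\lambda_-$.

It remains to locate $\lambda_c$. Without $\cR$, exchanging atoms and vacancies gives $f(\lambda)-f(-\lambda)=-\lambda$. By Theorem \ref{surface}(iii), the true free energy satisfies this identity up to $O(\zeta)$. If $\lambda_c>0$, then $f(\lambda_c)-f(-\lambda_c)\geq-2\eta\lambda_c$, so $\lambda_c\ls\zeta$. The case $\lambda_c<0$ is symmetric. This gives the formula for $\nu_c$ and completes the proof. \qed

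\end{document}
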